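\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\mv}{\rightsquigarrow}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Weyl}{Weyl}

\title{Differential $K$-Theory and the Distribution of Conformal Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine how the Weyl tensor and the curvature of a connection can be jointly distributed over a compact manifold of dimension $n\geq4$ with prescribed boundary data. After connected sum with conformally flat manifolds, characteristic integrals are the only constraints on limiting distributions. In dimension four no connected sum is needed. A finite symmetry group is allowed throughout. This computes the infimum of every nonnegative conformally invariant energy that depends pointwise on these curvatures. It also gives a converse to the obstructions furnished by the pushforward in differential equivariant $K$-theory.
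\end{abstract}

\section{Introduction}

Differential $K$-theory refines the index of a Dirac operator to an invariant that depends on geometry. For a finite group $\Gamma$ and a closed odd-dimensional Riemannian spin $\Gamma$-manifold $M$, Ortiz \cite{O} builds on \cite{HS} and \cite{Kl} to construct a conformally invariant pushforward
\[
\wp_\Gamma:\check K^0_\Gamma(M)\longrightarrow (R(\Gamma)\otimes\R)/R(\Gamma).
\]
He identifies it with the reduced eta invariant when the data bound, and when the action is free. Related index theorems and analytic pushforwards appear in \cite{FL}, \cite{BS} and \cite{Li}. These results tell us how to compute the pushforward. Here we ask what it measures.

One half of the answer is classical. Suppose that $M$ and a bundle with connection bound an $n$-manifold $X$, with Weyl tensor $W$ and bundle curvature $F$. By \cite{APS}, the eta invariant is congruent to the integral over $X$ of a polynomial of degree $n/2$ in $(W,F)$. A nonzero invariant therefore forces a definite amount of curvature on $X$. We prove the converse: characteristic integrals account for all the curvature that is forced.

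To make this precise, push the measure $|(W,F)|^{n/2}\,d\!\vol$ forward to the space of directions of $(W,F)$, taken modulo changes of frame and gauge. The result is a conformally invariant measure $\mu_X$. Our main result, Theorem~\ref{thm:main}, says that \emph{every} measure with the same characteristic integrals as $\mu_X$ is a limit of such measures. The approximating metrics and connections agree with the given ones near $\partial X$, and they live on connected sums of $X$ with conformally flat spin boundaries. If $n=4$, they live on $X$ itself.

For example, fix an $\mathrm{SU}(2)$-bundle over a compact connected oriented four-manifold of signature $\tau$, and fix product data near the boundary. Then
\[
\inf\int_X|W|^2+|F|^2=12\pi^2\,|\tau+\eta(\partial X)|+8\pi^2\left|\int_Xc_2\right|.
\]
Moreover, the metric and connection can be made simultaneously anti-self-dual, up to an arbitrarily small $L^2$ error, exactly when $\tau+\eta\leq0\leq\int c_2$. In every odd dimension at least three, some multiple of a spin manifold with connection bounds with arbitrarily small energy exactly when the pushforwards of all its natural bundles have finite order.

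Eta invariants were used to obstruct conformally flat fillings by Long and Reid \cite{LR}, Dai \cite{Da} and Moroianu \cite{Mo}. The infimum of the Weyl energy was introduced by Kobayashi \cite{Ko}. The closest earlier existence results are four-dimensional. Taubes \cite{T} produces anti-self-dual metrics after adding projective planes, and Kapovich \cite{Ka} makes a closed spin manifold conformally flat by adding a suitable summand. Malchiodi and Malizia \cite{MM1}, \cite{MM2} show that certain connected sums strictly lower the Weyl energy. Unlike the theorems of Taubes and Kapovich, ours is approximate. For $n\geq5$ our summand depends on the accuracy, and we do not remove it.

The proof concentrates curvature along submanifolds of codimension two, an idea that goes back to Regge \cite{R}. The intersections of these submanifolds are then removed using pieces of arithmetic hyperbolic manifolds. The pieces come from Millson's congruence argument \cite{Mi}, and the cutting is in the spirit of Charney and Davis \cite{CD}. The final duality argument is modelled on the theory of Young measures and null Lagrangians (cf. \cite{FM}).

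Section 2 states the main theorem, and Section 3 reduces it to a linear problem. The hyperbolic manifolds are built in Section 4. In Section 5 we use them to cancel any curvature against its mirror image. Section 6 completes the proof, and Section 7 contains the applications to eta invariants.

\section{Curvature measures}

Throughout, $n\geq4$ and $p=n/2$. The group $G$ is a compact connected Lie group, possibly trivial, with an invariant inner product on its Lie algebra $\mathfrak g$. The group $\Gamma$ is finite.

\subsection{Preliminaries}

Let $\mathcal W$ be the space of algebraic Weyl tensors on $\R^n$, and set
\[
\cC=\mathcal W\oplus(\Lambda^2\R^n\otimes\mathfrak g),\qquad
\cS=\{c\in\cC:|c|=1\}/(\mathrm{SO}(n)\times G).
\]
We identify $C(\cS)$ with the continuous invariant functions on $\cC$ that are positively homogeneous of degree $p$. Let $\cM$ be the cone of finite positive measures on $\cS$, with the weak topology. Each $c\in\cC$ defines $\delta_c\in\cM$ by $\int\ell\,d\delta_c=\ell(c)$, so $\delta_c$ has mass $|c|^p$. A reflection of $\R^n$ induces an involution of $\cS$, and we write $\mu\mapsto\bar\mu$ for its action on $\cM$.

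\begin{defn}
A \emph{configuration} is a compact oriented $n$-manifold $X$ with a conformal class and a principal $G$-bundle with connection. It may be disconnected and may have boundary. Its curvature is $c_X=(W,F)$, read in an oriented orthonormal frame. Its \emph{curvature measure} is given by
\[
\int\ell\,d\mu_X=\int_X\ell(c_X)\,d\!\vol,\qquad \ell\in C(\cS).
\]
The \emph{mass} of a subset of $X$ is the integral of $|c_X|^p$ over it.
\end{defn}

These integrals are conformally invariant. Reversing the orientation replaces $\mu_X$ by $\bar\mu_X$.

Pontryagin forms depend only on $W$ (cf. \cite{Av}, \cite{CS}). Hence every polynomial of total degree $n$ in the Pontryagin forms and the Chern--Weil forms of the bundle can be written $P(c_X)\,d\!\vol$. Let $\cP\subset C(\cS)$ be the finite-dimensional space of such $P$, which is zero for odd $n$. Let $\Pi_X\in\cP^*$ be the restriction of $\mu_X$ to $\cP$.

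Call a closed oriented manifold \emph{admissible} if it has a conformally flat metric and bounds a compact spin manifold. The manifolds $S^n$ and $S^1\times S^{n-1}$ are admissible, and so are connected sums of admissible manifolds \cite{Ku}.

\subsection{Main theorem}

A \emph{$\Gamma$-configuration} is a configuration with an action of $\Gamma$ that preserves all the data and is free on a dense open subset of $X$. We write $X\#_\Gamma N$ for the connected sum with a copy of $N$ at each point of a free orbit. The bundle is extended trivially over these copies.

\begin{thm}\label{thm:main}
Let $X$ be a $\Gamma$-configuration with $X/\Gamma$ connected, and let $\nu\in\cM$. The following are equivalent.
\begin{enumerate}
\item The restriction of $\nu$ to $\cP$ is $\Pi_X$.
\item There are connected admissible manifolds $N_i$ and $\Gamma$-configurations $X_i$ on $X\#_\Gamma N_i$, equal to $X$ near the boundary, such that $\mu_{X_i}\to\nu$.
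\end{enumerate}
If $n=4$, one may take $N_i=S^4$, so that the $X_i$ live on the given manifold and bundle.
\end{thm}

That (2) implies (1) follows from Stokes' theorem, since $N_i$ bounds. The converse is proved in Section 6.

\begin{cor}\label{cor:energy}
Let $e\in C(\cS)$ be nonnegative. The infimum of $\int e(W,F)\,d\!\vol$ over the configurations allowed in \emph{(2)} is
\[
\max\{\Pi_X(P):P\in\cP,\ P\leq e\}.
\]
\end{cor}

\begin{proof}
By the theorem the infimum is $v(\Pi_X)$, where $v(\Pi)=\inf\{\int e\,d\nu:\nu|_\cP=\Pi\}$. The restrictions of the $\delta_c$ span $\cP^*$, and $\bar\delta_c=-\delta_c$ on $\cP$, so $v$ is finite everywhere. It is sublinear, and is therefore the maximum of its linear minorants. An element $P\in\cP=\cP^{**}$ is a minorant exactly when $P\leq e$.
\end{proof}

\section{Moves}

\subsection{Linear fields}

A \emph{stabilization} of a configuration $X$ is obtained as follows. Add a disjoint admissible manifold with trivial bundle, perform finitely many oriented $0$-surgeries in the interior, and choose any conformal class and connection that are unchanged near $\partial X$. Stabilizations can be composed. A stabilization of a submanifold of codimension zero gives one of the ambient manifold.

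Let $Q$ be a flat configuration, meaning that $c_Q=0$. A \emph{linear field} on $Q$ is a pair $h=(u,a)$, where $u$ is a symmetric endomorphism of $TQ$ and $a$ is a $1$-form with values in the adjoint bundle. Multiplying the metric by $1+su$ and adding $sa$ to the connection gives a configuration $Q_s$ with curvature $s\,Lh+O(s^2)$. Define $\mu_h$ by using $Lh$ in place of $c_X$. Then
\begin{equation}\label{eq:lin}
s^{-p}\mu_{Q_s}\longrightarrow\mu_h\qquad(s\to0^+).
\end{equation}
We call $(Q,h)$ a \emph{linear configuration}. Its stabilizations are the flat stabilizations of $Q$, equipped with linear fields equal to $h$ near the boundary.

A linear field is \emph{pure gauge} if it is generated by a vector field, a conformal factor and an infinitesimal gauge transformation. On a simply connected open set, $Lh=0$ if and only if $h$ is pure gauge. This is the Poincar\'e lemma together with the linearized Weyl--Schouten theorem \cite{GG}. Suppose, then, that $Lh=Lh'$ on such a set. By cutting off the generators of $h-h'$, we can make $h$ equal to $h'$ near any compact subset without changing $Lh$. We call this a \emph{change of gauge}.

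Fix a linear map $c\mapsto h_c$ to fields on $\R^n$, with $u$ homogeneous quadratic and $a$ linear, such that $Lh_c=c$. Let $I(c)$ be the unit cube centered at the origin, with the field $h_c$. The cube of side $R$ with this field is isomorphic to $I(R^2c)$, and its measure is $R^n\delta_c$.

\begin{defn}
A \emph{move} is a pair $(\sum_{l=1}^m\delta_{c_l},\mu_h)$, where $m\geq0$, the $c_l$ are nonzero, and $(Q,h)$ is a stabilization of $\bigsqcup I(c_l)$. We write $\mu\mv\nu$ if $(\mu,\nu)$ is a limit of moves.
\end{defn}

The relation $\mv$ is closed and reflexive. It is preserved by sums, by positive scalars and by the involution.

\subsection{Realizing moves}

\begin{prop}\label{prop:realize}
Suppose that $\mu\mv\nu$ and that $X_i$ are configurations with $\mu_{X_i}\to\mu$. Then the $X_i$ have stabilizations whose curvature measures tend to $\nu$. The same holds for linear configurations. In particular, $\mv$ is transitive.
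\end{prop}

\begin{proof}
Choose moves $(\mu_i,\nu_i)\to(\mu,\nu)$, and fix $0<\varepsilon<1$. Let $I^+$ be the cube of side $1+\varepsilon$. Let $\beta$ be a cutoff supported in its interior and equal to one near the unit cube. Choose $\varepsilon'>0$ such that $\|\beta h_c\|_{C^2}\leq1$ whenever $|c|\leq\varepsilon'$.

Partition $\cS$ into finitely many Borel sets of diameter less than $\varepsilon'$ with $\mu$-null boundaries. For large $i$, the values of $\mu_i$ and $\mu_{X_i}$ on these sets differ by less than $\varepsilon$ in total. Fix such an $i$, and write $X=X_i$ and $\mu_i=\sum_{l=1}^m\delta_{c_l}$. Mass on $X$ has no atoms, so there are disjoint compact sets $A_l$ in the interior with the following properties. On $A_l$ the curvature is nonzero, and its direction is within $\varepsilon'$ of that of $c_l$. The mass $m_l$ of $A_l$ is at most $|c_l|^p$. Finally, $\sum(|c_l|^p-m_l)$ and the mass of $X\setminus\bigcup A_l$ are both less than $2\varepsilon$.

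Let $K$ be a large integer and put $s=K^{-1/p}$. At a point $x$ near $A_l$, choose a frame and gauge realizing the closeness of directions. Use normal coordinates and radial gauge, corrected by a cubic change of coordinates, a quadratic conformal factor and a quadratic gauge transformation. The configuration then differs from the flat one by $h_{c_X(x)}$ and terms of higher order. Dilate by the factor $r$ with $r^2|c_X(x)|=s|c_l|$. We obtain a chart on $I^+$ in which the difference is
\[
s\,h_{c'}+O(s^{3/2})\ \text{ in }C^2,\qquad |c'-c_l|\leq\varepsilon'|c_l|.
\]
Interpolating with $\beta$, we make the configuration equal to $I(c_l)_s$ near the unit cube. The rest of the chart then has mass $O(\varepsilon)|c_l|^p/K$.

Over a small region of $X$, these charts can be taken to be nearly parallel cubes of nearly equal size. For large $K$ we can therefore choose disjoint charts whose union differs from $A_l$ by mass less than $\varepsilon/m$. Each chart has mass $(1+O(\varepsilon))|c_l|^p/K$. Keep at most $K$ of them for each $l$. If there are fewer, supply each missing copy of $I(c_l)_s$ on a new sphere, by cutting off $sh_{c_l}$ with a fixed cutoff. Such a sphere has mass $O(|c_l|^p/K)$, so all the new spheres together have mass $O(\varepsilon)$.

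We now have $K$ disjoint copies of $\bigsqcup_l I(c_l)_s$, and their complement has mass $O(\varepsilon)$. The constant depends only on $n$, $G$ and the mass of $\mu$. Replace each copy by $Q_s$, where $(Q,h)$ gives the $i$th move. By (\ref{eq:lin}), the total measure of these pieces tends to $\nu_i$ as $K\to\infty$. Letting $\varepsilon$ tend to zero slowly with $i$ proves the first assertion.

In the linear case, use flat conformal charts and parallel trivializations. The normal form follows from Taylor's theorem and a change of gauge, and the rest of the argument is the same. For transitivity, apply the linear case to the linear configurations produced by a sequence of moves.
\end{proof}

\section{Hyperbolic walls}

Fix $k\geq1$, and let $\Hy^{k+1}=\{(x,t):x\in\R^k,\ t>0\}$. A function that passes from zero to one across a horosphere does so on a set whose volume is proportional to the area of the horosphere. We shall make the constant of proportionality arbitrarily small by changing the manifold below the horosphere.

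\subsection{An arithmetic manifold}

\begin{lem}\label{lem:arith}
There is a noncompact spin hyperbolic $(k+1)$-manifold $Z$ of finite volume, with distinct, properly embedded, co-oriented totally geodesic hypersurfaces $F_1,\dots,F_m$, having the following properties. Lift a small neighborhood of any cusp to a horoball $\{t\geq t_0\}$. Then:
\begin{enumerate}
\item the preimage of each $F_i$ in the horoball is empty, or is a periodic family of parallel vertical hyperplanes with the same co-orientation;
\item the normal directions of these families span $\R^k$;
\item for one distinguished cusp, $F_1,\dots,F_k$ are normal to the coordinate axes.
\end{enumerate}
\end{lem}

\begin{proof}
Give $\Z^{k+2}$ the form $x_1^2+\dots+x_{k+1}^2-x_{k+2}^2$. Let $\Delta_0$ be its group of isometries preserving one sheet of the hyperboloid. This is a lattice, and its cusps correspond to the finitely many orbits of primitive isotropic vectors up to sign \cite{Bo}. For a representative $w$ of each cusp, choose $k$ integral vectors in $w^\perp$ that are independent modulo $w$. For $w=e_{k+1}+e_{k+2}$ choose $e_1,\dots,e_k$. Let $\mathcal V$ be the union of the $\Delta_0$-orbits of these spacelike vectors, and take an integer $q>2\max_{v\in\mathcal V}\langle v,v\rangle$.

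Let $\Delta\subset\Delta_0$ be a torsion-free subgroup of finite index that is trivial modulo $q$ and lifts to the spin group. The image of a sufficiently deep congruence subgroup of the spin group will do. Put $Z=\Hy^{k+1}/\Delta$. Suppose that $v\in\mathcal V$ and $\gamma\in\Delta$, and that the hyperplanes $v^\perp$ and $(\gamma v)^\perp$ meet or are asymptotic. Then
\[
|\langle v,\gamma v\rangle|\leq\langle v,v\rangle,\qquad
\langle v,\gamma v\rangle\equiv\langle v,v\rangle\pmod q,
\]
so $\langle v,\gamma v\rangle=\langle v,v\rangle$. Thus either $\gamma v=v$, or the hyperplanes are asymptotic with the same co-orientation.

The hyperplanes $v^\perp$ form a locally finite family with finitely many $\Delta$-orbits. Let the $F_i$ be their images. Since $\langle v,w\rangle$ is an integer, a sufficiently small horoball at $w$ meets only those hyperplanes with $\langle v,w\rangle=0$. Properties (1)--(3) follow.
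\end{proof}

By (1) and (2), the cusp groups consist of translations.

\subsection{Construction of the walls}

Fix a smooth nonnegative radial kernel on $\Hy^{k+1}$, of integral one and supported in the open unit ball. \emph{Smoothing} a function on a complete hyperbolic manifold will mean convolving its lift with this kernel. Let $\chi_0(t)$ be the smoothing of the indicator of $\{t\geq1\}$. It vanishes for $t\leq1/3$ and equals one for $t\geq3$. For a closed rectangular box $B\subset\R^k$, set
\[
U_B=\Hy^{k+1}\setminus\big(B\times(0,10]\big).
\]

\begin{prop}\label{prop:wall}
For every $\varepsilon>0$ there exist a box $B$, a convex cocompact spin hyperbolic manifold $Y$ with finitely many components, and a smooth function $\chi:Y\to[0,1]$ with the following properties.
\begin{enumerate}
\item There are disjoint orientation-preserving isometric embeddings $\iota_1,\dots,\iota_b$ of a neighborhood of $\overline{U_B}$ into $Y$, with $b\geq1$, such that $\chi\circ\iota_a=\chi_0$ on $U_B$.
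\item On $Y_0=Y\setminus\bigcup\iota_a(U_B)$ the function $\chi$ has compact support. Its first two derivatives are bounded in terms of $k$ alone.
\item Outside a subset of volume at most $\varepsilon\,b\vol(B)$, the function $\chi|_{Y_0}$ is locally equal to zero or one.
\end{enumerate}
\end{prop}

\begin{proof}
We first construct $Y$. Take copies $Z_z$, indexed by $z\in\Z^m$, of $Z$ cut along the $F_i$. Glue them so that crossing $F_i$ in the positive direction raises $z_i$ by one. This gives a possibly disconnected $\Z^m$-cover $\widetilde Z$. For integers $K'\gg K\gg1$, let
\[
J=\Z^m\cap\big([0,K)^k\times[0,K')^{m-k}\big),\qquad T=\bigcup_{z\in J}Z_z.
\]
Since the $F_i$ are embedded, $T$ is locally an intersection of half-spaces. A complete connected locally convex hyperbolic manifold is the quotient of a convex subset of hyperbolic space by its holonomy group \cite[Chapter I.1]{CEG}. Dividing all of $\Hy^{k+1}$ by these groups, we obtain a complete spin manifold $Y$ containing $T$ as a convex deformation retract.

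By (1) and (2) of Lemma~\ref{lem:arith}, the cusps of $Z$ lift to embedded horoballs in $\widetilde Z$, and each end of $T$ is a vertical column over a compact convex polytope. Cutting off these columns by large geodesic hemispheres leaves a compact convex retract. Thus $Y$ is convex cocompact.

Next we construct the embeddings. Normalize the distinguished horoball to be $\{t\geq1/2\}$. Take $K$ divisible by the number of hyperplanes per period in each of the first $k$ families. In every lift of this horoball, the conditions $0\leq z_i<K$ for $i\leq k$ cut out a column over a translate of one box $B_0$, whose sides are comparable to $K$. The other indices vary by $O(K)$ on such a column. So the columns that lie entirely in $T$ account for all but a fraction $O(K/K')$ of the cross-sectional area of the distinguished ends of $T$. If there are $b$ such columns, then
\begin{equation}\label{eq:count}
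b\vol(B_0)\geq c_0|J|,
\end{equation}
where $c_0>0$ is independent of $K$ and $K'$.

The point of $B_0\times(0,\infty)$ nearest to $(x,t)$ has height $(d(x,B_0)^2+t^2)^{1/2}$. Hence the preimage of each open-ended column $B_0\times(1/2,\infty)$ under the nearest-point retraction $Y\to T$ is an embedded copy of
\[
U'=\{(x,t):d(x,B_0)^2+t^2>1/4\}.
\]
These copies are disjoint, and they define the $\iota_a$. We compose with a reflection of $B_0$ if necessary to preserve orientation. Let $B$ be the box obtained by moving each face of $B_0$ outward by $100$. Then $U'$ contains the unit neighborhood of $U_B$.

Finally we construct $\chi$. Let $T^D$ be $T$ with all its ends truncated at depth $D\geq1$. Let $\chi$ be the smoothing of the indicator of
\[
A=T^D\cup\bigcup_a\iota_a(\{t\geq1\}).
\]
On the unit neighborhood of $\iota_a(U_B)$, the set $A$ coincides with $\iota_a(\{t\geq1\})$. Properties (1) and (2) follow.

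For (3), we estimate the volume of the unit neighborhood of $\partial A$ within $Y_0$. First consider the parts of $\partial T^D$ in those $Z_z$ whose index lies within a distance $C_D$ of the complement of $J$. They contribute $O_D(|J|/K)$. If $C_D$ is large enough, the remaining parts are truncating horospheres whose unit neighborhoods lie in $T$. Comparison with $Z$ shows that they contribute $O(e^{-kD}|J|)$. The rest of $\partial A$ near $Y_0$ lies in the horospheres $\iota_a(\{t=1\})$, within bounded distance of the boundaries of the boxes. It contributes $O(bK^{k-1})$. By (\ref{eq:count}), the total is at most
\[
\big(O(e^{-kD})+O_D(1/K)\big)\,b\vol(B).
\]
Now choose $D$, then $K$, and then $K'$.
\end{proof}

To use these manifolds in dimension $n\geq k+2$, write $\R^n=\R^k\oplus V$, and let $S$ be the unit sphere of $V$. Taking $t$ to be the length of the $V$-component identifies $\R^n\setminus\R^k$ conformally with $\Hy^{k+1}\times S$. Let the holonomy groups of $Y$ act on $\Hy^{n+1}$. They remain convex cocompact and spin, so their conformal boundaries form an admissible manifold
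\begin{equation}\label{eq:N}
N=(Y\times S)\cup\partial_\infty Y.
\end{equation}
The $\iota_a$ extend to disjoint conformal embeddings into $N$ of the ball $S^n\setminus(B\times\{t\leq10\})$. We may therefore remove $b$ disjoint copies of $B\times\{t\leq10\}$ from a Euclidean domain and glue in the complement of these balls in $N$. This is a flat stabilization.

\section{Cancellation}

The goal of this section is the following.

\begin{prop}\label{prop:cancel}
For every $\mu\in\cM$, we have $\mu+\bar\mu\mv0$.
\end{prop}

Let $\cN=\{c\in\cC:\delta_c+\bar\delta_c\mv0\}$, a closed invariant cone. Approximation by atomic measures shows that $\mu+\bar\mu\mv0$ whenever $\mu$ is carried by $\cN$. So we must prove that $\cN=\cC$. By transitivity and closedness, we have the criterion
\begin{equation}\label{eq:crit}
\begin{gathered}
c\in\cN\ \text{ if, for every $\varepsilon>0$, we have }\ \delta_c+\bar\delta_c\mv\mu+\bar\mu\\
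\text{for some $\mu$ with mass less than $\varepsilon$ outside $\cN$.}
\end{gathered}
\end{equation}

Call a field $h$ on $\R^n$ a \emph{corrugation} of $c$ if $h-h_c$ is bounded in $C^2$. On a cube of side $R$, we can cut off $h-h_c$ in a unit collar of the boundary. This gives a move starting from $R^n\delta_c$, in which the collar has mass $O(R^{n-1})$. Dividing by $R^n$ and applying (\ref{eq:crit}), we see that $c\in\cN$ whenever $c$ has a corrugation with $Lh$ everywhere in $\cN$.

\subsection{Waves}

For a nonzero covector $\xi$, a \emph{wave} in the direction $\xi$ is an element
\[
\big(\Weyl(\xi^2\circ A),\ \xi\wedge a\big)\in\cC.
\]
Here $A$ is a symmetric $2$-tensor, $\circ$ is the Kulkarni--Nomizu product, and $a$ is a $\mathfrak g$-valued covector. For a $2$-plane $\omega$, identified with its unit area form, an \emph{elementary curvature} on $\omega$ is an element
\[
\big(\alpha\Weyl(\omega\otimes\omega),\ \omega\otimes\zeta\big),\qquad \alpha\in\R,\ \zeta\in\mathfrak g.
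\]
Elementary curvatures are waves. They span $\cC$, because sectional curvatures determine a curvature tensor. Diagonalizing $A$ on $\xi^\perp$ shows that a wave in the direction $\xi$ is a sum of elementary curvatures on planes containing $\xi$.

We shall use three kinds of fields.

(i) Let $w$ be a wave in the direction $\xi$, and let $\rho$ be a smooth periodic function of mean zero. Then $\rho(\xi\cdot x)w=Lh$ for a field $h$ that depends periodically on $\xi\cdot x$. Indeed, take constant multiples of $fA$ and $f'a$, where $f''=\rho$.

(ii) Let $\rho$ be a smooth doubly periodic map of mean zero from $\omega$ to the elementary curvatures on $\omega$. Then $\rho=Lh$ for a periodic field pulled back from $\omega$. Indeed, the curvatures of $f\,\mathrm{id}_\omega$ and of $*df$ are constant multiples of $\Delta f$, and we can solve the Poisson equation on a torus.

(iii) Let $(r,\theta)$ be polar coordinates about a point of $\omega$, and let $\pi_\theta$ be orthogonal projection onto the angular direction. A \emph{cone field} is a field
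\[
\mathbf e=(\alpha\,\pi_\theta,\ \zeta\,d\theta),
\]
defined away from the axis $\{r=0\}$.

\begin{lem}\label{lem:cone}
Let $\psi$ be a smooth function that is independent of $\theta$ and vanishes near the axis. Then $L(\psi\mathbf e)$ is a wave at every point, and it vanishes where $\psi$ is locally constant. If $\psi$ depends only on $r$ and equals one for large $r$, then $L(\psi\mathbf e)$ is elementary on $\omega$. In that case its integral over $\omega$ can be any elementary curvature on $\omega$, for a suitable choice of $(\alpha,\zeta)$.
\end{lem}

\begin{proof}
The Euclidean metric divided by $r^2$ is $g_\Hy+d\theta^2$ on $\Hy^{n-1}\times S^1$. The perturbed metric is $g=g_\Hy+\vartheta^2$, where $\vartheta=f\,d\theta$ and $f^2=1+s\alpha\psi$. Its curvature tensor is a combination of $g_\Hy\circ g_\Hy$ and $\vartheta^2\circ(\operatorname{Hess}f/f)$. The first of these equals $g\circ(g-2\vartheta^2)$ and has no Weyl part. The second, together with the bundle curvature $s\zeta\,d\psi\wedge d\theta$, gives a wave in the direction $d\theta$.

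If $\psi=\psi(r)$, only the plane $\omega$ is perturbed. Its total Gauss curvature is $-\pi\alpha s+O(s^2)$, and the total bundle curvature is $2\pi s\zeta$.
\end{proof}

\subsection{Proof of cancellation}

We show by induction on $j$ that every sum of $j$ waves lies in $\cN$. This will prove Proposition~\ref{prop:cancel}. The case $j=0$ is trivial. Assume the assertion for $j-1$.

We first reduce to sums of $j$ elementary curvatures. Let $c=\sum_{i=1}^jw_i$, where $w_i$ is a wave in the direction $\xi_i$. Write $w_i=\sum_lc_{il}$, with the $c_{il}$ elementary on planes containing $\xi_i$. Choose smooth periodic functions $\rho_l$ of mean one with disjoint supports. By (i), $c$ has a corrugation with
\[
Lh=\sum_{i,l}\rho_l(\xi_i\cdot x)\,c_{il}.
\]
At each point this is a sum of $j$ elementary curvatures, which gives the reduction.

So let $c=\sum_{i=1}^jc_i$, with $c_i$ elementary on $\omega_i$, and let $\pi_i$ be orthogonal projection onto $\omega_i$. Since $\cN$ is closed, we are free to perturb the planes.

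Suppose first that $2j>n$. Take the planes rational, and put $\Lambda_i=\pi_i(\Z^n)$. The map $\R^n/\Z^n\to\prod\omega_i/\Lambda_i$ is not onto, so its image misses a product of small discs. By (ii), we can concentrate the $i$th term in the $i$th disc. The resulting corrugation has at most $j-1$ nonzero terms at each point, and so $c\in\cN$.

Now suppose that $2j\leq n$. Take the planes independent, and put $V=\bigoplus\omega_i$ and $k=n-2j$. The map $(\pi_1,\dots,\pi_j)$ is an isomorphism on $V$, so there is $0<\delta<1$ with
\begin{equation}\label{eq:delta}
\max_i|\pi_iy|>\delta|y|\qquad\text{for all }y\in V\setminus\{0\}.
\end{equation}
Choose lattices $\Lambda_i\subset\omega_i$ whose nonzero vectors have length at least $1000$. Let $\Lambda\subset V$ be the preimage of their product. We call the affine subspaces $v+V^\perp$, for $v\in\Lambda$, the \emph{strata}. Near a stratum, write $y$ for the $V$-component measured from $v$, and put $t=|y|$ and $r_i=|\pi_iy|$.

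Let $\sigma$ be a smooth function that vanishes on $[0,1/2]$ and equals one on $[1,\infty)$. By Lemma~\ref{lem:cone} and (ii), there are cone fields $\mathbf e_i$ and a corrugation of $c$ whose curvature is the sum, over $i$ and over all translates by $\Lambda_i$, of
\[
L\big(\sigma(r_i/30\delta)\,\mathbf e_i\big).
\]
By (\ref{eq:delta}), all $j$ families can contribute at once only within distance $30$ of a stratum.

We next make the tubes conical near the strata. Choose a smooth function $\phi$ with $0<\phi(t)\leq t$, equal to $t$ for $t\leq20$ and to $30$ for $t\geq40$. Put
\[
\psi_i=\chi_0(t)\,\sigma\big(r_i/\delta\phi(t)\big),
\]
where $\chi_0$ is as in Section 4. If $k=0$, let $\chi_0$ be any smooth function that vanishes for $t\leq1/3$ and equals one for $t\geq3$. Near each stratum, add $\sum_i(\psi_i-\sigma(r_i/30\delta))\mathbf e_i$ to the field. The result is a corrugation $h$ with $Lh=\sum_iL(\psi_i\mathbf e_i)$ for $t<100$.

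Each $\psi_i$ is invariant under rotations of $\omega_i$, so each term is a wave. Where $t>3$, at least one term vanishes, by (\ref{eq:delta}). Thus $Lh\in\cN$ except within distance $3$ of the strata. Moreover, for $t<20$ we have
\[
Lh=L(\chi_0(t)\,h_S),\qquad h_S=\sum_i\sigma(r_i/\delta t)\,\mathbf e_i.
\]
Under the identification of the complement of the stratum with $\Hy^{k+1}\times S$, the field $h_S$ is pulled back from the unit sphere $S$ of $V$. By (\ref{eq:delta}) again, $Lh_S$ is everywhere a sum of $j-1$ waves. Consequently, for any hyperbolic $(k+1)$-manifold $Y$, the pullback of $h_S$ to $Y\times S$ has curvature in $\cN$.

Cut off $h-h_c$ on a cube of side $R$. After a change of gauge, we may assume that $h=\chi_0h_S$ for $t\leq15$, except within bounded distance of the boundary of the cube.

If $k\geq1$, apply Proposition~\ref{prop:wall}. Pack the strata with disjoint translates of $B$, leaving gaps of density less than $\varepsilon$. Discard the boxes near the boundary of the cube, and divide the rest into batches of $b$, with fewer than $b$ left over. For each batch, glue in the manifold (\ref{eq:N}) with the field $\chi h_S$. This field agrees with $h$ along the gluing, and it extends by zero over the remaining points of $\partial_\infty Y$. On $Y_0\times S$ its curvature is bounded independently of $\varepsilon$, and lies in $\cN$ wherever $\chi$ is locally zero or one. The total mass outside $\cN$ is therefore at most
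\[
C\varepsilon R^n+O_\varepsilon(R^{n-1}),
\]
with $C$ independent of $\varepsilon$. Do the same on a cube with the opposite orientation, divide by $R^n$, and apply (\ref{eq:crit}).

If $k=0$, the strata are points. Take two copies of the cube with opposite orientations. Remove the balls $\{t<10\}$ that are not near the boundary, and glue corresponding spheres by inversion. Near such a sphere, the manifold is conformally a cylinder $\R\times S$ and the field is pulled back from $S$. So the result is a smooth stabilization of the pair of cubes. Its measure has the form $\mu+\bar\mu$, with mass $O(R^{n-1})$ outside $\cN$. Again (\ref{eq:crit}) applies, and the induction is complete.\qed

\section{Proof of the main theorem}

\subsection{The invariants of moves}

\begin{prop}\label{prop:dual}
If $\mu,\nu\in\cM$ have the same restriction to $\cP$, then $\mu\mv\nu$.
\end{prop}

\begin{proof}
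Cutting off $h_c$ on a sphere gives $0\mv\delta_c+\lambda$ for some $\lambda\in\cM$. Add the mirror image of this relation and cancel $\lambda+\bar\lambda$. We get $0\mv\delta_c+\bar\delta_c$, and hence $0\mv\mu+\bar\mu$ for every $\mu$.

It follows that $\mv$ is symmetric. Indeed, if $\mu\mv\nu$, then
\[
\nu\mv\nu+\bar\mu+\mu\mv\nu+\bar\nu+\mu\mv\mu.
\]
Also, $\mu+\lambda\mv\nu+\lambda$ implies $\mu\mv\nu$, as one sees by adding $\bar\lambda$. So there is a linear space $\mathcal D$ of signed measures such that $\mu\mv\nu$ exactly when $\mu-\nu\in\mathcal D$.

This space is weak-$*$ closed. By the Krein--\v Smulian theorem, it suffices to consider bounded sequences. For such a sequence, the positive and negative parts converge along a subsequence, and the relation $\mv$ is closed. By the Hahn--Banach theorem, it remains to show that every $\ell\in C(\cS)$ annihilating $\mathcal D$ lies in $\cP$.

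Proposition~\ref{prop:cancel} shows that $\ell$ changes sign under reflections. Next, let $w$ be a wave. Use corrugations of type (i), with $\rho$ approximating a function that takes the values $\pm1$. These give $\delta_c\mv\frac12(\delta_{c+w}+\delta_{c-w})$, so $\ell$ is affine on every line parallel to a wave. Since $\cC$ has a basis of waves, $\ell$ is a polynomial. It is homogeneous of degree $n/2$, so it vanishes if $n$ is odd.

For even $n$, we follow the proof of Gilkey's theorem in \cite{ABP}. Choose a basis of $\mathfrak g$. By the invariant theory of the orthogonal group, $\ell$ is a linear combination of complete contractions of one volume form with $n/2$ factors, each of which is $W$ or a component of $F$. The alternation of $W$ over three indices vanishes, so the volume form takes exactly two indices from each factor. By the Bianchi identity, we may assume that these are the first two. The remaining indices contract to traces of powers of the matrix-valued $2$-form $W$. Thus $\ell\,d\!\vol$ is a polynomial in the Pontryagin forms and the components of $F$. Averaging over $G$ gives $\ell\in\cP$.
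\end{proof}

\subsection{Proof in arbitrary dimension}

Assume (1) of Theorem~\ref{thm:main}. The nonfree set has codimension at least two, so the quotient by $\Gamma$ of the free part of the interior is connected. Exhaust it by compact connected submanifolds $Q_i$ of codimension zero. Then $\mu_{Q_i}\to\mu_X/|\Gamma|$. By Propositions~\ref{prop:realize} and~\ref{prop:dual}, the $Q_i$ have stabilizations $Q_i'$ whose measures tend to $\nu/|\Gamma|$.

We may assume that $Q_i'$ is connected. To see this, cut off the normal form at a point. This makes the configuration flat near that point, and the curvature stays bounded on the small ball that is altered. Conformal connected sums can therefore be made with an arbitrarily small change of measure (cf. \cite{Ko}).

It follows that $Q_i'\cong Q_i\#N_i$ relative to the boundary, where $N_i$ is a connected sum of admissible manifolds and copies of $S^1\times S^{n-1}$. Since $G$ is connected, the bundle is the trivial extension of the original one. Lift $Q_i'$ to the $\Gamma$-cover that is trivial over $N_i$, and glue it back into $X$. The unchanged part of $X$ has mass tending to zero. This proves (2).

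\subsection{Proof in dimension four}

Now let $n=4$. It suffices to remove the summand $N_i$ from $Q_i'$ with an arbitrarily small change of measure. We use two results from hyperbolic geometry.
\begin{itemize}
\item For every $R$, some hyperbolic knot complement in $S^3$ contains an embedded ball of radius $R$ \cite{PS}.
\item The standard smooth $S^4$ can be obtained from a hyperbolic four-manifold of finite volume, all of whose cusp sections are $3$-tori, by filling each cusp with $D^2\times T^2$ \cite{I1}, \cite{I2}.
\end{itemize}
We also need an elementary case of collapse with bounded curvature \cite{CG}. Fix a metric on the solid torus $H=D^2\times S^1$ that is a product near its flat boundary. Arrange that $H$ contains a ball whose boundary has a collar isometric to a unit round cylinder. Write $S^1_\delta$ for a circle of length $\delta$.

\begin{lem}\label{lem:fill}
Consider an end $T^3\times[0,\infty)$ that is either a hyperbolic cusp, or the product of a three-dimensional hyperbolic cusp with a circle. For any $\delta>0$, it can be truncated and filled by $D^2\times T^2$, along any identification, with mass $O(\delta)$. The filling contains a conformal copy of $H\times S^1_\delta$.
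\end{lem}

\begin{proof}
The product $H\times S^1_\delta$ has mass $O(\delta)$. After an isotopy the identification is linear, so the boundary of this product defines a flat metric $g_1$ on $T^3$.

Level off the warping function far out in the end, so that the metric becomes a product $dt^2+g_0$ with $\vol(g_0)\leq\delta$. Then shrink $g_0$ exponentially to $\lambda^2g_0$, and level off again. These steps have uniformly bounded curvature and total volume $O(\delta)$. Next use the metric $dt^2+\lambda^2g_t$, where $g_t$ is a path of translation-invariant metrics from $g_0$ to $g_1$ that is constant near its ends. The size of its curvature is independent of $\lambda$, and its volume is $O(\lambda^3)$. Take $\lambda$ small, and attach $H\times S^1_\delta$ scaled by $\lambda$.
\end{proof}

\begin{lem}\label{lem:surgery}
Let $\Sigma$ be an embedded $k$-sphere in the interior of a four-dimensional configuration, where $k=1$ or $2$. Suppose that its normal bundle and the $G$-bundle near it are trivialized. Then surgery on $\Sigma$ can be performed inside an arbitrarily small neighborhood, so that the altered part has arbitrarily small mass.
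\end{lem}

\begin{proof}
After a conformal change, the induced metric on $\Sigma$ is that of a unit sphere. In Fermi coordinates for the given framing, the metric $g$ then agrees along $\Sigma$ with the round metric $g_0$ near a great sphere $S^k\subset S^4$. Let $r$ be the distance to $\Sigma$, and let $A$ be the connection form. Choose a cutoff $\beta(r)$ that vanishes for $r\leq\rho e^{-L}$, equals one for $r\geq\rho$, and satisfies
\[
|\beta'|\leq C/(rL),\qquad|\beta''|\leq C/(r^2L).
\]
The metric $g_0+\beta(g-g_0)$ and the connection $\beta A$ have curvature $O(1+1/(rL))$ in the transition region. Their mass in $\{r\leq\rho\}$ is therefore $O(\rho^2+1/L)$. So we may assume that a punctured neighborhood of $\Sigma$ is conformal to
\[
(\Hy^{k+1}\setminus B_R)\times S^{3-k},
\]
with trivial connection, for some hyperbolic ball $B_R$.

If $k=2$, replace $\Hy^3$ by a knot complement containing a ball of radius $R+1$. Fill its end along the meridian by Lemma~\ref{lem:fill}. The new piece is $(S^3\setminus B_R)\times S^1=D^3\times S^1$, as required.

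If $k=1$, replace $\Hy^2$ by the double of a regular ideal polygon with a large even number of sides. This is a punctured sphere containing a disc of radius $R+1$. Level off each cusp at circumference $\delta$. This costs mass $O(\delta)$ and leaves boundary components $S^1_\delta\times S^2$.

To cap them, apply Lemma~\ref{lem:fill} to the hyperbolic four-manifold above. We obtain a metric on $S^4$ of mass $O(\delta)$ that contains $H\times S^1_\delta$. Remove the product of the chosen ball in $H$ with $S^1_\delta$. All circles in $S^4$ are isotopic, so what remains is $D^2\times S^2$. Its boundary is identified with $S^1_\delta\times S^2$ up to a twist in $\pi_1\mathrm{SO}(3)=\Z/2$. Attach this same cap at every cusp. The number of cusps is even, so the twists cancel. The new piece is $D^2\times S^2$ with the prescribed framing.
\end{proof}

The connected manifold $N_i$ is oriented cobordant to $S^4$. Cancel the handles of index $0$ and $5$. Then trade those of index $1$ and $4$ for handles of index $3$ and $2$, which changes the cobordism but not its ends. Thus $N_i$ is converted into $S^4$ by finitely many surgeries on circles and $2$-spheres. These can be taken to miss the ball used for the connected sum, and the bundle is trivial on the rest of $N_i$. Applying Lemma~\ref{lem:surgery} to each surgery converts $Q_i\#N_i$ into $Q_i$, with its original bundle. This completes the proof of Theorem~\ref{thm:main}.\qed

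\section{The reduced eta invariant}

\subsection{Four-manifolds with boundary}

Let $n=4$ and $G=\mathrm{SU}(2)$. Normalize the norms so that
\[
p_1=\frac{|W^+|^2-|W^-|^2}{4\pi^2}\,d\!\vol,\qquad
c_2=\frac{|F^-|^2-|F^+|^2}{8\pi^2}\,d\!\vol.
\]

\begin{thm}
Fix a bundle over a compact connected oriented four-manifold $X$ of signature $\tau$. Fix a product metric and connection near $\partial X$. Let $\eta$ be the eta invariant of the odd signature operator of $\partial X$, and put $\kappa=\int_Xc_2$. Then, taking infima over all metrics and connections with these boundary data,
\begin{align*}
\inf\int_X|W|^2+|F|^2&=12\pi^2|\tau+\eta|+8\pi^2|\kappa|,\\
\inf\int_X|W^+|^2+|F^+|^2&=12\pi^2\max(\tau+\eta,0)+8\pi^2\max(-\kappa,0).
\end{align*}
\end{thm}

\begin{proof}
By \cite{APS}, $\int_Xp_1=3(\tau+\eta)$. The form $\alpha p_1+\beta c_2$ is bounded above by the first integrand exactly when $|\alpha|\leq4\pi^2$ and $|\beta|\leq8\pi^2$. It is bounded above by the second exactly when $0\leq\alpha\leq4\pi^2$ and $-8\pi^2\leq\beta\leq0$. Now apply Corollary~\ref{cor:energy}.
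\end{proof}

\subsection{What the pushforward detects}

Let $n$ be even and $G=\mathrm U(r)$. Let $M$ be a closed Riemannian spin $\Gamma$-manifold of dimension $n-1$, carrying an equivariant Hermitian bundle $V$ of rank $r$ with invariant unitary connection. A \emph{filling} is a spin $\Gamma$-configuration that bounds these data and is a product near its boundary. Let $\|M\|$ be the infimum of the masses of all fillings.

Call a bundle $E$ \emph{natural} if it is a tensor product of exterior powers of $V$ and of $(TM\oplus\R)\otimes\mathbb C$. With its induced connection, it defines a class $\check E\in\check K^0_\Gamma(M)$. Let $\wp_e(\check E)\in\R/\Z$ be the value of $\wp_\Gamma(\check E)$ at the identity of $\Gamma$. The bundle $E$ extends over any filling $X$. The boundary case of Ortiz's conjecture \cite[\S6.2]{O}, together with \cite{APS}, gives
\begin{equation}\label{eq:push}
\wp_e(\check E)=\xi(D_E)=\Pi_X\big(\hat A\operatorname{ch}E\big)\pmod\Z.
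\end{equation}

Let $\Lambda_\Gamma\subset\cP^*$ be the group of all $\Pi_X$, where $X$ is a closed spin $\Gamma$-configuration. By Thom's computation of rational bordism, $\cP\cong H^n(B\mathrm{Spin}\times B\mathrm U(r);\R)$ and $\Lambda_{\{e\}}$ is a full lattice. Since $|\Gamma|\Lambda_{\{e\}}\subset\Lambda_\Gamma\subset\Lambda_{\{e\}}$, the group $\Lambda_\Gamma$ is a full lattice too. Give $\cP^*$ the norm dual to the supremum norm on $\cS$.

\begin{thm}
Suppose that $M$ has a filling $X$. Then
\[
\|M\|=\operatorname{dist}(\Pi_X,\Lambda_\Gamma).
\]
Moreover, some nonempty disjoint union of copies of $M$ has fillings of arbitrarily small mass if and only if $\wp_e(\check E)$ has finite order for every natural bundle $E$. If $\Gamma$ is trivial, this equivalence holds without assuming that $M$ has a filling.
\end{thm}

\begin{proof}
Gluing two fillings shows that their characteristic integrals differ by an element of $\Lambda_\Gamma$. Every element of $\Pi_X+\Lambda_\Gamma$ arises from a filling with connected quotient, by adding closed configurations and taking equivariant connected sums. The formula now follows from Corollary~\ref{cor:energy}, with $e(c)=|c|^p$.

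Thus some multiple of $M$ has $\|\cdot\|=0$ exactly when $\Pi_X\in\Lambda_\Gamma\otimes\mathbb Q$. The degree $n$ parts of the classes $\hat A\operatorname{ch}E$ span the rational characteristic classes. So, by (\ref{eq:push}), this condition says that every $\wp_e(\check E)$ is rational. For the last assertion, note that $\Omega^{\mathrm{Spin}}_{n-1}(B\mathrm U(r))$ is finite, so some multiple of $M$ has a filling.
\end{proof}

In particular, once $M$ has a filling, the values of $\wp_\Gamma$ at the nontrivial elements of $\Gamma$ give no further obstruction to filling a multiple of $M$ with small energy.

\end{document}
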